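\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bE}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cc}{{\mathsf c}}
\newcommand{\bb}{{\mathsf b}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title[Critical fluctuations at fixed range]{Critical stationary fluctuations in irreversible spin systems of fixed range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a class of irreversible, discrete-time reaction--diffusion dynamics which includes noisy majority-vote models. The dimension and the interaction range are large, but no parameter varies with the volume. We show that on $\Z^d$ exponential ergodicity ends at a critical point, where the magnetization started from the all-plus state decays like $t^{-1/2}$. At this point, on a torus of volume $V$, the stationary magnetization is of order $V^{3/4}$ and, after normalization, converges to the law with density proportional to $e^{-y^4}$. On the time scale $V^{1/2}$ it converges to a diffusion with cubic drift, and the rescaled density field projects onto it. The proof uses no formula for the stationary state and no reference measure.
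\end{abstract}

\maketitle

\section{Introduction}

At a critical point the order parameter of a spin system ceases to obey the central limit theorem. Its fluctuations are expected to depend only on dimension and symmetry, even out of equilibrium, where the stationary state is unknown. Grinstein, Jayaprakash and He \cite{GJH} argued that local dynamics with an up--down symmetry have the critical behavior of the Ising model, whether or not they are reversible. The majority-vote model \cite{dO} is the standard example. Combined with the finite-size theory of \cite{BZ}, this predicts that above dimension four the critical magnetization on a torus of volume $V$ has order $V^{3/4}$ and a quartic limit law.

Non-Gaussian critical limits were first proved for mean-field models \cite{EN,Daw}, and then for Kac interactions whose range diverges \cite{BPRS,MW,GMW}. For the irreversible reaction--diffusion process of De Masi, Ferrari and Lebowitz \cite{DFL}, in one dimension, Dagallier and Landim \cite{DL} derived a nonlinear diffusion for the critical magnetization. Cardoso, Landim and Tsunoda \cite{CLT} then obtained the quartic law under the stationary state. In these two works the exchanges on the torus of side $n$ are accelerated by $n^2$, so a particle travels a macroscopic distance between two reactions. The introduction of \cite{CLT} singles out short-range systems as the open case.

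In this paper we prove the quartic law for irreversible dynamics in which nothing is accelerated and no range diverges. The update rule is chosen once, and only the volume tends to infinity. The critical point is then a property of the infinite system. It is not explicit, and fluctuations at all scales contribute to its value.

More precisely, we treat attractive spin systems with parallel updates, in high dimension and with a large fixed range. Our first result constructs the critical point and identifies the relaxation there. The second gives, at that point, the stationary law of the magnetization and its limiting dynamics. To our knowledge, no such limit was previously known for an irreversible spin system whose rule does not depend on the volume.

The entropy method of \cite{DL,CLT} requires an explicit measure close to the stationary state, and we have none at fixed range. We work instead with the response of a spin to the initial condition. It is a sum over paths, in the spirit of the random walk representation of \cite{HS,NS}, and each path is weighted by an expectation for the dynamics with a line of defects. Differentiating such a weight produces a second path. We show that the resulting estimates close without an infinite hierarchy. The main estimate compares, to second order in the bias, the weight of a path in an arbitrary environment with its weight in a symmetric one. The sign of the cubic term in the reaction then controls the response at all times. The argument is organized as a bootstrap, as is customary for the lace expansion \cite{HaS}.

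We finally recall related work at equilibrium. The quartic law was obtained by renormalization group methods for weakly coupled $|\varphi|^4$ models in \cite{MPS,Park}. For the Ising model on tori of dimension $d>4$, Liu, Panis and Slade \cite{LPS} proved non-Gaussian behavior in the critical window. A general approach to mean-field exponents of equilibrium models is developed in \cite{DMPS}. These works start from the Gibbs measure. Out of equilibrium, Gaussian stationary fluctuations for a weak reaction were proved in \cite{GJMM}.

Section \ref{sec:model} introduces the model and states the results. In Section \ref{sec:main} we derive the limit theorem from estimates on the torus. In Section \ref{sec:paths} we construct the critical point and prove these estimates, assuming a theorem on path weights. That theorem is proved in Section \ref{sec:marks}.

\section{Model and results}\label{sec:model}

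Let $\Lambda$ be either the torus $\T_n^d$, of volume $V=n^d$, or $\Z^d$, in which case we set $n=V=\infty$. Write $|x|$ for the distance to the origin in the maximum norm. Fix an integer $R\ge1$ and put
\[
\e=(2R+1)^{-d},\qquad J(x)=\e\,\one\{|x|\le R\}.
\]
Let $f:[-1,1]\to\R$ be smooth and odd, and assume that for some $c_f>0$
\begin{equation}\label{f}
f'(0)=1,\qquad 0<f'(u)\le 1-c_fu^2\quad (|u|\le1).
\end{equation}
Fix $\beta_1\in(1,2]$ with $\beta_1f(1)<1$, and set $\phi=\beta f$ for $0<\beta\le\beta_1$.

The dynamics is the following Markov chain. Given $\sigma_{t-1}$, the spins $\sigma_t(x)\in\{-1,1\}$, $x\in\Lambda$, are independent, with means
\[
\phi(h_t(x)),\qquad h_t:=J*\sigma_{t-1}.
\]
Thus each step consists of a diffusion followed by a reaction. We denote the transition operator by $P$. It is convenient to allow any initial condition $\sigma_0=p\in[-1,1]^\Lambda$.

For example, let $f(u)=u-bu^3$ with $0<b<1/3$. With probability $2b\beta$ a site adopts the majority of three randomly sampled neighbors, with probability $(1-3b)\beta$ it copies one neighbor, and otherwise it tosses a fair coin. The Glauber rates in \cite{CLT} are also a mixture of majority, voter and noise updates. On the torus, detailed balance forces $\operatorname{artanh}\phi(J*\sigma(x))$ to be affine in $\sigma$, so this example is irreversible for large $R$.

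Define
\[
u_t(x;p)=\E_p[\sigma_t(x)],\qquad m_t(a)=u_t(0;a\one),\qquad m_t=m_t(1).
\]
Since $\phi$ is increasing, chains driven by the same uniform variables remain ordered. Hence $m_t$ is nonincreasing, and any two such chains differ at a given site at time $t$ with probability at most $m_t$. In particular, the invariant measure is unique if $m_t\to0$.

\begin{theorem}\label{thm1}
There is an absolute constant $d_0$ with the following property. Let $d\ge d_0$, let $f$ satisfy \eqref{f}, and let $R\ge R_0(d,f)$. There exists $\beta_c=1+O(\e)$ such that, on $\Z^d$, $m_t$ decays exponentially for every $\beta<\beta_c$, whereas at $\beta=\beta_c$
\[
c\,t^{-1/2}\le m_t\le C\,t^{-1/2},\qquad t\ge1 .
\]
\end{theorem}

On the torus the chain has a unique invariant measure $\mu^n_{\rm ss}$. Let $M_t=\sum_x\sigma_t(x)$, and let $\mathcal Y^*$ be a random variable with density proportional to $e^{-y^4}$. The next theorem is our main result.

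\begin{theorem}\label{thm2}
Let $d,f,R$ be as in Theorem \ref{thm1} and let $\beta=\beta_c$. There are constants $a_n,b_n$, bounded away from $0$ and $\infty$, such that under $\mu^n_{\rm ss}$
\[
a_nV^{-3/4}M_0\ \Longrightarrow\ \mathcal Y^*\qquad(n\to\infty),
\]
with convergence of the second moment. Moreover, the finite-dimensional distributions of the stationary process $t\mapsto a_nV^{-3/4}M_{\lfloor b_nV^{1/2}t\rfloor}$ converge to those of the stationary solution of
\begin{equation}\label{sde}
{\rm d}\mathcal Y_t=-2\mathcal Y_t^3\,{\rm d}t+{\rm d}W_t .
\end{equation}
\end{theorem}

On this scale the other modes of the density field vanish.

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm2}, for every continuous function $H$ on the unit torus, $a_nV^{-3/4}\sum_xH(x/n)\sigma(x)$ converges in law under $\mu^n_{\rm ss}$ to $(\int H)\,\mathcal Y^*$.
\end{corollary}

\begin{remark}
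The results are expected for all $d\ge5$, and we make no attempt to optimize $d_0$. We do not prove that $a_n$ and $b_n$ converge; the law of $M_0/\E[M_0^2]^{1/2}$ converges regardless. We make no claim for $\beta>\beta_c$. Parallel updates are used in the proof, so the continuous-time process of \cite{DFL} at a fixed exchange rate is not covered.
\end{remark}

Throughout, $\cc$ denotes an exponent which may change from line to line and depends on no parameter. Only finitely many such exponents occur. On the torus we consider times up to $T_n=n^{\bb}$, where the integer $\bb\ge5$ is chosen large in terms of these exponents. Then $d_0$ is chosen large, in particular so that $T_n^{\cc}\le V^{1/100}$ for all of them. Finally $R$, and then $n$, are taken large.

\section{Proof of Theorem \ref{thm2} and Corollary \ref{cor}}\label{sec:main}

In this section $\Lambda=\T^d_n$ and $\beta=\beta_c$. Write $\partial_y$ for the derivative with respect to the initial value $p(y)$. Set
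\[
s=n^4,\qquad U_t(p)=\sum_xu_t(x;p),\qquad \Phi=U_s/V,\qquad q_k(\sigma)=\Var_\sigma\big(U_k(\sigma_1)\big).
\]
The function $\Phi$ serves as the slow variable. The next result is proved in Section \ref{sec:paths}.

\begin{proposition}\label{prop}
For $n$ large the following estimates hold.

{\rm(i)} For $1\le t\le T_n$ we have $m_t\le Ct^{-1/2}$ and
\[
\sum_x\sup_p|\partial_yu_t(x;p)|\le Ct,\qquad \sum_z\sup_p|\partial_z\partial_yU_t(p)|\le Ct^{\cc}.
\]

{\rm(ii)} For $s\le t\le2s$, uniformly in $x$ and $p$, with $\Phi=\Phi(p)$,
\[
u_t(x;p)=\Phi-\lambda_{n,t}\Phi^3+O\big(V^{-2/3}|\Phi|+s^{\cc}\Phi^4+V^{-4/5}\big),
\]
where $|\lambda_{n,t}|\le Cs$ and $\lambda_n:=\lambda_{n,2s}/s\ge c$.

{\rm(iii)} $cV\le\E_0[q_k(\sigma_t)]\le CV$ for $k\ge1$ and $t+k<T_n$. Here $\E_0$ refers to $p=0$.
\end{proposition}

We first record a consequence of (i). Suppose that a function $F$ changes by at most $b$ when one spin is flipped. By the monotone coupling, $P^tF$ then changes by at most $C(1+t)b$. Revealing the spins one at a time and applying Azuma's inequality, we obtain for $t\le T_n$ and every $p$
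\begin{equation}\label{azuma}
\mathbb P_p\big[\,|F(\sigma_t)-\E_pF(\sigma_t)|\ge r\,\big]\le2\exp\{-cr^2/(t^3Vb^2)\}.
\end{equation}
For $F=\Phi$ we may take $b=Cs/V$.

Consider the stationary chain, and put $Y_k=V^{1/4}\Phi(\sigma_{ks})$ and $\delta=sV^{-1/2}$.

\begin{lemma}\label{lem:var}
There are constants $\nu_n\in[c,C]$ such that $\delta^{-1}\Var(Y_1\mid\sigma_0)-\nu_n\to0$ in $L^1(\mu^n_{\rm ss})$.
\end{lemma}

\begin{proof}
The conditional expectation of $\Phi(\sigma_s)$ given $\sigma_j$ is $U_{2s-j}(\sigma_j)/V$. Hence $\delta^{-1}\Var(Y_1\mid\sigma_0)=F(\sigma_0)$, where
\[
F=\frac1{sV}\sum_{j=0}^{s-1}P^jq_{2s-j-1}.
\]
Fix a site $w$ and write $U_k=F_0+\sigma(w)F_1$, with $F_0,F_1$ independent of $\sigma(w)$. Under a product measure, the derivative of $\Var U_k$ with respect to the mean $\bar\sigma$ of $\sigma(w)$ is $2\Cov(F_0,F_1)-2\bar\sigma(EF_1)^2$. The covariance is at most the sum over sites of the products of the oscillations of $F_0$ and $F_1$. By (i), the derivative is therefore $O(s^\cc)$. Thus one flip changes $q_k$ by at most $Cs^\cc$, and $F$ by at most $Cs^\cc/V$.

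Let $\tau=\lfloor T_n/2\rfloor$ and $\nu_n=\E_0F(\sigma_\tau)$. By (iii), $\nu_n\in[c,C]$. Couple the stationary chain with the chain started from $0$. At time $\tau$ the two values of $F$ differ in $L^1$ by at most $Cs^\cc m_\tau$, which vanishes if $\bb$ is large. For the second chain, $F(\sigma_\tau)-\nu_n\to0$ in $L^1$ by \eqref{azuma}.
\end{proof}

\begin{lemma}\label{lem:drift}
We have $\sup_n\E[Y_0^4]<\infty$, and $\delta^{-1}\E[Y_1-Y_0\mid\sigma_0]+\lambda_nY_0^3\to0$ in $L^1$.
\end{lemma}

\begin{proof}
The function $\Phi$ is increasing. At time $\tau$ the stationary chain lies between the chains started from $\pm\one$, for which $\Phi$ has mean $\pm m_{\tau+s}$. By \eqref{azuma}, $|\Phi|\le C\tau^{-1/2}$ outside an event of $\mu^n_{\rm ss}$-probability at most $Ce^{-\sqrt V}$. We may disregard this event, since all our variables are bounded by powers of $V$. On its complement $s^\cc|\Phi|=o(1)$, if $\bb$ is large. As $P^s\Phi=U_{2s}/V$, part (ii) gives
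\begin{equation}\label{drift}
B:=\E[Y_1-Y_0\mid\sigma_0]=-\delta\lambda_nY_0^3+o(\delta)\,(1+|Y_0|^3).
\end{equation}
Since $\delta Y_0^2=s\Phi^2=o(1)$, we also have $B^2=o(\delta)(1+Y_0^4)$. By stationarity,
\[
0=\E[Y_1^2-Y_0^2]=\E\big[2Y_0B+B^2+\Var(Y_1\mid\sigma_0)\big].
\]
With Lemma \ref{lem:var} this yields $2\lambda_n\E[Y_0^4]\le C+o(1)\E[Y_0^4]$, which is the moment bound. The second assertion now follows from \eqref{drift}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Take a subsequence along which $\lambda_n\to\lambda$ and $\nu_n\to\nu$, and decompose $Y_{\lfloor t/\delta\rfloor}$ into a martingale and a predictable part. By \eqref{azuma}, the martingale increments have fourth moment $O(s^\cc/V)=o(\delta)$. By Lemma \ref{lem:var} and the martingale invariance principle \cite[Chapter 7]{EK}, the martingale converges to $\sqrt\nu\,W$.

By Lemma \ref{lem:drift}, the predictable part differs from $-\lambda_n\int_0^tY^3_{\lfloor r/\delta\rfloor}{\rm d}r$ by a term which vanishes locally uniformly in probability. The integrand is bounded in $L^{4/3}$. So the process is tight, and each limit is a continuous stationary solution of ${\rm d}Y=-\lambda Y^3{\rm d}t+\sqrt\nu\,{\rm d}W$. This solution is unique in law. With
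\[
a_n=(\lambda_n/2\nu_n)^{1/4},\qquad b_n=(a_n^2\nu_n)^{-1},
\]
the process $a_nY_{\lfloor b_nt/\delta\rfloor}$ therefore converges along the whole sequence to the stationary solution of \eqref{sde}. Its marginal is the law of $\mathcal Y^*$.

It remains to return to the spins. Let $H$ be bounded and $s\le t\le2s$. By (ii), \eqref{azuma} and the bound on $\E[Y_0^4]$,
\begin{equation}\label{replace}
V^{-3/4}\sum_xH(x/n)\sigma_t(x)-\Big(V^{-1}\sum_xH(x/n)\Big)Y_0\ \longrightarrow\ 0\quad\text{in }L^2,
\end{equation}
uniformly in $t$. Taking $H=1$ and using stationarity completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply \eqref{replace} with $t=s$, and recall that $a_nY_0\Rightarrow\mathcal Y^*$.
\end{proof}

\section{Path weights and the critical point}\label{sec:paths}

In this section we prove Theorem \ref{thm1} and Proposition \ref{prop}. If $\beta<1$, then $m_t\le\beta^t$, so we assume $\beta\in[1/2,\beta_1]$. From now on constants are independent of $R$, $n$, $\beta$ and of all times.

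A \emph{path} is a sequence $X=(X_i)_{r\le i\le t}$ with $J(X):=\prod_{r<i\le t}J(X_i-X_{i-1})>0$. Its \emph{marks} are the points $(i,X_i)$ with $r<i\le t$. Modify the chain by replacing each marked spin $\sigma_i(X_i)$ with an independent uniform variable on $[-1,1]$. The \emph{weight} of $X$ is the expectation, for the modified chain,
\[
\Psi_X(p)=\E_p\Big[\prod_{r<i\le t}\phi'(h_i(X_i))\Big].
\]
We write $\Psi_X(r',\sigma)$ for the same quantity when the chain starts from $\sigma$ at time $r'\le r$.

Let $F$ be smooth on $[-1,1]^\Lambda$. Half the difference of its values at $\sigma(x)=\pm1$ is the average of $\partial_xF$ over $\sigma(x)\in[-1,1]$. Hence
\begin{equation}\label{chain}
\partial_y\E_p[F(\sigma_1)]=\sum_xJ(x-y)\,\phi'(h_1(x))\,\E_p^{x}[\partial_xF(\sigma_1)],
\end{equation}
where $\sigma_1(x)$ is uniform under $\E^x_p$. Iterating, we get
\begin{equation}\label{paths}
\partial_yu_t(x;p)=\sum_{X:(0,y)\to(t,x)}J(X)\Psi_X(p).
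\end{equation}
By translation invariance,
\[
Z_t(a):=m_t'(a)=\sum_{X}J(X)\Psi_X(a\one),
\]
the sum being over paths of length $t$ from $(0,0)$. We put $Z_t=Z_t(0)$.

Let $\bar h_t(x;p)=\E_p[h_t(x)]$ and $K_t(x-y)=\sup_p\partial_y\bar h_t(x;p)$. This derivative is the sum in \eqref{paths} with the last factor $\phi'$ omitted. The Markov property gives $K_1=J$ and $K_{t+t'}\le2K_t*K_{t'}$. Define
\[
\ell_t=\min\{Rt^{1/2+1/d},n\},\qquad g_t(x)=\frac{\ell_t}{(\ell_t+|x|)^{d+1}},\qquad G_t=t^6g_t ,
\]
and note that $\sum_xg_t(x)\le C$. For a constant $A\ge1$ to be fixed below, and $T\le T_n$, our bootstrap hypothesis is
\begin{equation}\tag{H$_T$}
K_t\le At^3g_t\quad\text{and}\quad m_t\le At^{-1/2}\qquad\text{for }1\le t<T .
\end{equation}
Constants may depend on $A$ unless we say otherwise, and $R$ is large in terms of $A$.

We write $\theta$ for any function of the form
\[
\theta(u)=C\big(\e\,u^{\cc-d/2}+T^{\cc}/V\big),\qquad u\ge1,
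\]
where $C$ and $\cc$ may change from line to line. By our choice of parameters $\theta\le C\e$. Moreover, for the fixed powers $j$ that occur, $\sum_{u\le v\le2T}v^j\theta(v)$ is bounded by another function $\theta(u)$.

For a path starting at time $r$, let
\[
\rho_j(X;p)=\Psi_{X_{[r,j]}}(p)\big/\Psi_{X_{[r,j-1]}}(p),
\]
where $X_{[r,j]}$ is the restriction of $X$. If $p=0$ and $r=0$, then $\rho_j$ depends only on the increments $\xi_1,\dots,\xi_j$ of $X$, and we denote it by $\rho(\xi_1,\dots,\xi_j)$. The following theorem is proved in Section \ref{sec:marks}.

\begin{theorem}\label{thm:w}
Assume {\rm(H$_T$)}. For paths and times up to $T$, the following hold.

{\rm(a)} $|\partial_y\log\Psi_X(r,\sigma)|\le C\sum_jG_{j-r}(X_j-y)$, the sum being over the marks. Also $|m_t^{(k)}(a)|\le Ct^\cc$ for $k\le4$.

{\rm(b)} If $X$ and $X'$ start at time $r$, then $\E_p[\Psi_X(r,\sigma_r)\Psi_{X'}(r,\sigma_r)]\le C\,\Psi_X(p)\Psi_{X'}(p)$.

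{\rm(c)} For $D\ge1$, replacing $X$ by $X_{[j-D,j]}$ changes $\log\rho_j(X;p)$ by at most $\theta(D)$.

{\rm(d)} If two sequences of increments, possibly of different lengths, have the same last $D\ge0$ terms, then their values of $\log\rho$ differ by at most $\theta(D+1)$.

{\rm(e)} Let $X$ end at time $t$ and let $p\in[-a,a]^\Lambda$. Let $\bar m_j=2Aj^{-1/2}$ or, if $m_j(a)\le2a$ for all $j<t$, let $\bar m_j=2a$. Then, summing over the marks of $X$,
\[
\log\frac{\Psi_X(p)}{\Psi_X(0)}=\sum_j\Big\{\log f'\big(\bar h_j(X_j;p)\big)+O(\e\,\bar m_j^2)\Big\}.
\]
\end{theorem}

We draw three immediate consequences. By (c), cutting a path costs a bounded factor:
\begin{equation}\label{cut}
\Psi_X(p)=e^{O(\e)}\,\Psi_{X_{[r,i]}}(p)\,\Psi_{X_{[i,t]}}(p).
\end{equation}
By (c) and (d), translating a path in time changes $\Psi_X(0)$ by a factor $e^{O(\e)}$. Finally, since $f'\le1$ and $\sum_{j\le t}j^{-1}\le1+\log t$, part (e) gives
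\begin{equation}\label{sup}
\Psi_X(p)\le2t^{1/2}\,\Psi_X(0)\qquad\text{for every }p .
\end{equation}

We shall use Birkhoff's contraction theorem \cite{Bir} in the following form. Let $\mathcal B_1,\dots,\mathcal B_k$ be matrices with positive entries, whose cross-ratios $\mathcal B(\alpha,\gamma)\mathcal B(\alpha',\gamma')/\mathcal B(\alpha,\gamma')\mathcal B(\alpha',\gamma)$ are bounded by a constant. Let $v,v'$ be nonzero nonnegative vectors. Then the logarithm of the entrywise ratio of $\mathcal B_1\cdots\mathcal B_kv$ and $\mathcal B_1\cdots\mathcal B_kv'$ has oscillation at most $Ce^{-ck}$.

Let $\Q_t$ be the probability $Z_t^{-1}J(X)\Psi_X(0)$ on paths of length $t$ from $(0,0)$. Let $S_t\in\Z^d$ be the sum of the increments, and let $k_t$ be the law of $X_t$.

\begin{lemma}\label{lem:walk}
Assume {\rm(H$_T$)}. For times up to $T$, the following hold.

{\rm(i)} $Z_{t+t'}=e^{O(\e)}Z_tZ_{t'}$.

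{\rm(ii)} $\Q_t[|S_t|^q]\le C_q(Rt^{1/2+1/d})^q$ for all $q\ge1$, and $k_t\le Ct^{5/2}g_t$, with constants independent of $A$. On the torus, $c/V\le k_t\le C/V$ if $t\ge n^3/2$.

{\rm(iii)} For each $D$ there is $r_D\in\R$ such that, for $2D\le t\le t'$,
\[
\log(Z_{t'}/Z_t)=(t'-t)\,r_D+O\big(t'\theta(D)+e^{-ct/D}\big).
\]
\end{lemma}

\begin{proof}
Part (d) of Theorem \ref{thm:w} gives (i), and also $\Q_{t+t'}\le e^{C\e}\,\Q_t\otimes\Q_{t'}$ as laws of increments.

Let $\mu_q(t)$ be the $q$-th moment of one coordinate of $S_t$. Odd moments vanish by symmetry. For even $q$, with $t_1=\lfloor t/2\rfloor$ and $t_2=t-t_1$,
\[
\mu_q(t)\le e^{C\e}\sum_{i\text{ even}}\binom qi\mu_i(t_1)\mu_{q-i}(t_2).
\]
For small $\e$, the quantity $e^{C\e}\sum_{i=1,2}(t_i/t)^{q/2+q/d}$ is bounded away from $1$ from above, uniformly in $q\ge2$ and $t\ge2$. The moment bound follows by induction on $q$ and $t$.

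Next let $D=\lceil t^{3/d}\rceil$ and $N=\lfloor t/D\rfloor$, and condition on all increments except $\xi_D,\xi_{2D},\dots,\xi_{ND}$. In each factor $\rho(\xi_1,\dots,\xi_j)$, set all these free increments but the most recent to $0$. By (d), this changes $\log\Psi_X(0)$ by at most $t\theta(D)\le C\e$. The result is a sum of functions of one free increment each, with oscillations at most $\sum_u\theta(u)\le C\e$.

Thus the conditional law of the free increments is within a factor $2$ of a product measure whose marginals lie between $J/2$ and $2J$. Write each marginal as $\frac12J+\frac12J'$, with $J'\le3J$. Outside an event of probability $e^{-N/8}$, at least $N/4$ increments are drawn from $J$. The local limit bound $J^{*k}\le C(\e k^{-d/2}+1/V)$ then gives
\[
\|k_t\|_\infty\le C\big(\e\,t^{3/2-d/2}+1/V\big)\le Ct^{5/2}\ell_t^{-d}.
\]
If $t\ge n^3/2$, then $N\ge n^{5/2}$ and $J^{*k}$ is within a factor $2$ of $1/V$ for $k\ge N/4$. This gives the two-sided bound on the torus. Since $k_t\le2k_{t_1}*k_{t_2}$, we also have
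\[
k_t(x)\le C\max_i\|k_{t_i}\|_\infty\,\max_i\Q_{t_i}\big[|S_{t_i}|\ge|x|/2\big].
\]
The moment bound with $q=d+1$ completes the proof of (ii).

For (iii), replace $\rho(\xi_1,\dots,\xi_j)$ by $\rho(\xi_{j-D+1},\dots,\xi_j)$ whenever $j>D$. Then $Z_t=e^{O(t\theta(D))}\,v\mathcal A^{t-D}\one$, where $v$ is a positive vector and $\mathcal A$ is a nonnegative matrix indexed by sequences of $D$ increments. By (d), $\mathcal A^D$ has positive entries and cross-ratios $e^{O(\e)}$. Let $e^{r_D}$ and $\psi$ be the Perron eigenvalue and eigenvector of $\mathcal A$. The maximum of $e^{-kr_D}\mathcal A^k\one/\psi$ decreases with $k$, and its minimum increases. By Birkhoff's theorem their ratio is $1+O(e^{-ck/D})$. This proves (iii).
\end{proof}

We can now close the bootstrap. This is where the sign of the nonlinearity is used.

\begin{lemma}\label{lem:boot}
There is $A=A(d,f)$ such that, for $R$ large, {\rm(H$_T$)} holds whenever $Z_t\le3$ for all $t<T$.
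\end{lemma}

\begin{proof}
The hypothesis (H$_1$) is empty. Assume (H$_t$) and $Z_i\le3$ for all $i\le t$. We prove both bounds at time $t$. By \eqref{paths}, \eqref{sup} and Lemma \ref{lem:walk},
\begin{equation}\label{K}
K_t\le Ct^{1/2}Z_t\,k_t\le Ct^3g_t,
\end{equation}
with $C$ independent of $A$. This is the first bound if $A\ge C$.

For the second we may assume $t\ge2$. Let $t'=\lceil t/2\rceil\le i<t$. Cut each path at time $i$ and apply (e) to the second piece, for which $\sum_j\bar m_j^2\le4A^2$. Since $Z_{t-i}\le3$ and $\log f'(u)\le-c_fu^2$, we obtain
\[
Z_t(a)\le4Z_i(a)\exp\Big\{-c_f\sum_{i\le j<t}m_j(a)^2\Big\}.
\]
Integration in $a$ shows first that $m_t(a)\le4m_i(a)$ for $a\ge0$ and all such $i$. Taking $i=t'$, we deduce
\[
m_t'(a)\,e^{c_ft\,m_t(a)^2/48}\le4m'_{t'}(a).
\]
Integrate over $a\in[0,1]$ and use $m_{t'}\le A(t')^{-1/2}$. This gives
\[
\int_0^{\sqrt t\,m_t}e^{c_fu^2/48}\,{\rm d}u\le6A .
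\]
If $A$ is large enough, it follows that $\sqrt t\,m_t\le A$.
\end{proof}

Suppose that $Z_t=1+O(\e)$ for all $t\le T$. Then
\begin{equation}\label{small}
c\le Z_t(a)\le2\qquad\text{for }t\le T,\ |a|\le t^{-1/2}.
\end{equation}
Indeed, by induction on $t$ we have $m_j(|a|)\le2|a|$ for $j<t$, and (e) applies with $\bar m_j=2|a|$.

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\Lambda=\Z^d$. If $Z_t\le3$ for all $t$, then (H$_T$) holds for all $T$. Lemma \ref{lem:walk}(i) and subadditivity then give
\begin{equation}\label{rate}
Z_t=e^{rt+O(\e)},\qquad r\le0 .
\end{equation}
Since $Z_1=\beta$, this forces $\beta\le1+C\e$.

Let $\mathcal S$ be the set of $\beta$ for which there is $T$ with $Z_T<1/2$ and $Z_t<2$ for all $t\le T$. This set is open and contains $[1/2,1)$. If $\beta\in\mathcal S$, then $Z_t\le3$ for all $t$, by induction from Lemma \ref{lem:boot} and the bound $Z_t\le e^{C\e}Z_TZ_{t-T}$. Moreover $r<0$ in this case. By \eqref{sup}, $m_t\le2t^{1/2}Z_t$, so $m_t$ decays exponentially.

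Define $\beta_c=\sup\{\beta:[1/2,\beta]\subset\mathcal S\}$. Then $1\le\beta_c\le1+C\e<\beta_1$. By continuity, $Z_t\le3$ for all $t$ at $\beta_c$. If we had $r<0$ there, \eqref{rate} would place $\beta_c$ in the open set $\mathcal S$, contrary to its definition. Hence
\begin{equation}\label{crit}
Z_t=1+O(\e)\qquad\text{for all $t$, at }\beta=\beta_c .
\end{equation}
The upper bound on $m_t$ is part of (H$_T$). By \eqref{small}, $m_t\ge m_t(t^{-1/2})\ge ct^{-1/2}$.
\end{proof}

In the rest of this section $\Lambda=\T^d_n$ and $\beta=\beta_c$. A superscript $\infty$ refers to $\Z^d$. We first show that the torus is critical to high precision.

\begin{lemma}\label{lem:torus}
We have $Z_t=1+O(\e)$ for $t\le T_n$, and $Z_t/Z_s=1+O(V^{-2/3})$ for $s\le t\le2s$.
\end{lemma}

\begin{proof}
Let $D=\lceil n^{1.8}\rceil$ and $t_0=\lceil n^{1.9}\rceil$, so that $\theta(D)\le V^{-0.85}$. On $\Z^d$, letting $t'\to\infty$ in Lemma \ref{lem:walk}(iii) and using \eqref{crit} gives $|r^\infty_D|\le\theta(D)$. Therefore $Z^\infty_{2t_0}/Z^\infty_{t_0}=1+O(V^{-0.8})$.

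On the torus we argue by induction on $T\le T_n$. Assume that $Z_t\le3$ for $t<T$, so that (H$_T$) holds. Let $t\le\min\{T,2t_0\}$, and view torus configurations as periodic configurations on $\Z^d$. Started from a periodic configuration, one step of each of the two chains can be coupled to agree on $\{|x|<n/2\}$. Replacing the steps one at a time yields
\[
|m_t(a)-m^\infty_t(a)|\le C\sum_{i<t}\ \sum_{|x|\ge n/2}K^\infty_i(x)\le V^{-10}.
\]
The last inequality follows from \eqref{K} and Lemma \ref{lem:walk}(ii) with $q$ large. The second derivatives of both functions are at most $Ct^\cc$. Taking $a=V^{-5}$, we find $|Z_t-Z_t^\infty|\le V^{-1}$.

If $T\ge2t_0$, Lemma \ref{lem:walk}(iii) on the torus now gives $r_D=O(V^{-0.8})$. Hence $Z_{t'}/Z_t=1+O(V^{-2/3})$ for $t_0\le t\le t'\le T$. In either case $Z_T=1+O(\e)$, which completes the induction.
\end{proof}

The next lemma says that after time $s$ the mean of every spin is determined by the single number $\Phi(p)$. Let $\mathcal F_t=m_t\circ m_s^{-1}$.

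\begin{lemma}\label{lem:closure}
For $s\le t\le2s$ and all $x$ and $p$, $|u_t(x;p)-\mathcal F_t(\Phi(p))|\le V^{-4/5}$.
\end{lemma}

\begin{proof}
Let $D=n^2$, so that $2s\,\theta(D)\le V^{-0.9}$. In \eqref{paths}, replace each factor $\rho_j(X;p)$ with $j>D$ by $\rho_j(X_{[j-D,j]};p)$. By (c), up to factors $1+O(V^{-0.9})$,
\[
\partial_yU_s=v_y\,\mathcal A_{D+1}\cdots\mathcal A_s\one,\qquad
\partial_yu_t(x)=v_y\,\mathcal A_{D+1}\cdots\mathcal A_t\one_x .
\]
Here $v_y$ is a nonnegative vector and the $\mathcal A_j$ are nonnegative matrices, indexed by the last $D$ positions of the path. The vector $\one_x$ is the indicator that the last position is $x$.

Consider a product $\mathcal B=\mathcal A_{i+1}\cdots\mathcal A_{i+n^3}$ with $i\ge n^3$. Its entry $\mathcal B(\alpha,\gamma)$ is a sum over paths $X$ on the time interval $[i,i+n^3]$ which start at the last point of $\alpha$ and end with $\gamma$. By (c), the product of the factors $\rho_j$ along $X$ is within a constant factor of $\Psi_X(p)$. By (e), the same is true of $\Psi_X(0)$, because $\sum_j\bar m_j^2\le C$ on this interval. Cut $X$ at the first point of $\gamma$, and sum over the first piece using Lemma \ref{lem:walk}(ii). We find that $\mathcal B(\alpha,\gamma)$ is within a constant factor of a positive number which does not depend on $\alpha$. So $\mathcal B$ has bounded cross-ratios.

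There are $n-1$ consecutive such blocks before time $s$. By Birkhoff's theorem there is a number $\varrho(p)$, independent of $y$, such that
\begin{equation}\label{prop-grad}
\partial_yu_t(x;p)=\varrho(p)\,\partial_y\Phi(p)\,\big(1+O(V^{-0.9})\big).
\end{equation}

Choose $a$ with $m_s(a)=\Phi(p)$. Move $p$ to $a\one$ by raising the coordinates below $a$ and lowering those above $a$, at relative speeds which keep $\Phi$ constant. This is possible because all partial derivatives of $\Phi$ are positive and $\Phi(p)=\Phi(a\one)$. Each coordinate moves by at most $2$. By \eqref{prop-grad} and \eqref{K}, $u_t(x;\cdot)$ changes by at most $CV^{-0.9}\sum_yK_t(x-y)\le V^{-4/5}$. Its final value is $m_t(a)=\mathcal F_t(\Phi(p))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
By Lemmata \ref{lem:torus} and \ref{lem:boot}, (H$_{T}$) holds for $T=T_n$. The first two bounds in (i) follow from this and \eqref{K}. The third follows from \eqref{paths}, (a) and \eqref{sup}.

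For (ii), we expand the odd function $\mathcal F_t$, which satisfies $\mathcal F_t'(m_s(a))=Z_t(a)/Z_s(a)$. By (a) and \eqref{small}, its fourth derivative is $O(s^\cc)$ on $|m|\le cs^{-1/2}$. By Lemma \ref{lem:torus}, $\mathcal F_t'(0)=1+O(V^{-2/3})$. As $a\to0$ we have $m_j(a)=aZ_j+o(a)$, so (e) with $\bar m_j=2a$ yields
\[
\log\frac{Z_t(a)}{Z_t}=t\,a^2\Big(\tfrac12f'''(0)+O(\e)\Big)+o(a^2).
\]
Consequently $\lambda_{n,t}:=-\mathcal F_t'''(0)/6=-(t-s)f'''(0)/6+O(\e s)$. By \eqref{f}, $f'''(0)\le-2c_f$, so $\lambda_n\ge c$. Taylor's formula and Lemma \ref{lem:closure} give (ii) when $|\Phi|\le cs^{-1/2}$. For larger $|\Phi|$, the term $s^\cc\Phi^4$ dominates all others.

For (iii), let $\nabla_w$ denote half the difference between the values at $\sigma(w)=\pm1$. The means of the spins are bounded away from $\pm1$. The Bessel and Efron--Stein inequalities, followed by Jensen's inequality, give
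\[
c\sum_w\big(\E_0\nabla_wU_k(\sigma_{t+1})\big)^2\le\E_0[q_k(\sigma_t)]\le\sum_w\E_0\big[\nabla_wU_k(\sigma_{t+1})^2\big].
\]
By (a), $\nabla_wU_k(\sigma)$ is within a constant factor of $\sum_XJ(X)\Psi_X(t+1,\sigma)$, the sum being over paths of length $k$ from $(t+1,w)$. At $\sigma=\sigma_{t+1}$ this sum has mean $e^{O(\e)}Z_k$. By (b), its second moment is bounded. This proves (iii).
\end{proof}

\section{Proof of Theorem \ref{thm:w}}\label{sec:marks}

We assume (H$_T$) throughout. The derivative of the weight of one path involves a second path, so we begin by enlarging the class of weights.

A \emph{mark} is now a triple $(j,x,w)$, where $1\le j\le T$, $x\in\Lambda$ and $w$ is a smooth positive function on $[-1,1]$. Some marks are declared to be \emph{defects}. Given a finite system $\Gamma$ of marks, start the chain from $\sigma$ at time $r$ and replace the spins at the later defects by independent uniform variables. Let $\Psi_\Gamma(r,\sigma)$ be the expectation of the product of $w(h_j(x))$ over the marks with $j>r$. Let $\bE_\Gamma$ be the expectation for this chain after reweighting by that product. The starting point $(r,\sigma)$ is omitted when it is clear.

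A path $Y$ is a system of defects with $w=\phi'$. We write $Y^\circ$ for this system without its last mark. All our systems have a bounded number of marks at each time, and the functions $w$ belong to a finite list built from $\phi$. Each lemma is proved for an arbitrary such bound and list, and is applied finitely many times.

In Lemmata \ref{lem:lip} and \ref{lem:mix} we also allow the spins at one time $t_0$ to have means $\lambda\phi(h_{t_0})$, with $0\le\lambda\le1$. This only multiplies by $\lambda$ those terms of \eqref{der} and \eqref{der2} whose path has an intermediate point at time $t_0$, and we omit this factor.

Iterating \eqref{chain}, we obtain the basic identity
\begin{equation}\label{der}
\partial_y\log\Psi_\Gamma(r,\sigma)=\sum_{(j,x,w)\in\Gamma}\ \sum_{Y:(r,y)\to(j,x)}J(Y)\,\Psi_{Y^\circ}\,\omega(Y)\;\bE_{\Gamma\cup Y^\circ}\Big[\frac{w'}{w}(h_j(x))\Big].
\end{equation}
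Here $\omega(Y)=\Psi_{\Gamma\cup Y^\circ}/(\Psi_\Gamma\Psi_{Y^\circ})$ if $Y^\circ$ avoids the defects of $\Gamma$, and $\omega(Y)=0$ otherwise. Similarly, for an observable $\psi=\psi(h_t(z))$,
\begin{equation}\label{der2}
\begin{split}
\partial_y\bE_\Gamma[\psi]={}&\sum_{Y:(r,y)\to(t,z)}J(Y)\Psi_{Y^\circ}\,\omega(Y)\,\bE_{\Gamma\cup Y^\circ}[\psi'(h_t(z))]\\
&+\sum_{(j,x,w)\in\Gamma}\ \sum_{Y:(r,y)\to(j,x)}J(Y)\Psi_{Y^\circ}\,\omega(Y)\,B(Y),
\end{split}
\end{equation}
where $B(Y)=\bE_{\Gamma\cup Y^\circ}[(w'/w)(h_j(x))\,(\psi-\bE_\Gamma\psi)]$. Let $\Gamma'=\Gamma\cup Y^\circ$, and let $\Gamma''$ be $\Gamma'$ with the additional mark $(j,x,C+w'/w)$, which is not a defect. Then
\begin{equation}\label{B}
|B(Y)|\le C\,|\bE_{\Gamma'}\psi-\bE_\Gamma\psi|+C\,|\bE_{\Gamma''}\psi-\bE_\Gamma\psi| ,
\end{equation}
and both $\Gamma'$ and $\Gamma''$ coincide with $\Gamma$ after time $j$.

We need two elementary tools. First, let $\pi$ be a product probability measure on $[-1,1]^\Lambda$, and suppose that $|\partial_x\log F|\le a_x$ and $|\partial_x\log F'|\le b_x$. Then
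\begin{equation}\label{cov}
\big|\log\pi[FF']-\log\pi[F]-\log\pi[F']\big|\le\sum_xa_xb_x=:\langle a,b\rangle .
\end{equation}
For one coordinate, the difference on the left is an average of covariances of $\log F$ and $\log F'$ under tilted measures. Integrating out a coordinate preserves the assumptions, so the general case follows by induction.

Second, since $\ell$ is increasing and subadditive, $\min\{G_i(x),G_j(y)\}\le CG_{i+j}(x+y)$. As in \cite{BJ}, this gives
\begin{equation}\label{3P}
G_i(x)G_j(y)\le C\,G_{i+j}(x+y)\,\{G_i(x)+G_j(y)\},\qquad i,j\ge1 .
\end{equation}
In particular $G_i*G_j\le C(i+j)^6G_{i+j}$, and the same argument gives $g_i*g_j\le Cg_{i+j}$. Splitting paths at time $t_0$, or after one step, we deduce from (H$_T$) that
\begin{equation}\label{apriori}
\sum_{Y:(r,y)\to(j,x)}J(Y)\Psi_{Y^\circ}(r,\sigma)\le C_0\,G_{j-r}(x-y),\qquad 0\le r<j\le T .
\end{equation}

Set $G_0=\one_{\{0\}}$ and
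\[
L_\Gamma(r,y)=\sum_{(j,x,w)\in\Gamma:\,j\ge r}G_{j-r}(x-y),\qquad
v_i(z)=C_2\sum_{r\le i}\big\langle L_\Gamma(r),G_{i-r}(z-\cdot)\big\rangle ,
\]
where $C_2\ge1$ is fixed in the next proof. Since $\|G_u\|_\infty\le\theta(u)$, the convolution bound gives, for $u\ge1$,
\begin{equation}\label{pair}
\big\langle L_\Gamma(r),G_u(x-\cdot)\big\rangle\le\theta(u),\qquad \big\langle v_i,G_u(x-\cdot)\big\rangle\le\theta(u),\qquad v_i\le C .
\end{equation}
These bounds hold whatever the positions of the marks. For a path $Y$, let $I(Y)$ be the sum of $v_i(Y_i)$ over the marks of $Y^\circ$.

\begin{lemma}\label{lem:lip}
For all systems $\Gamma,\Gamma'$ and all starting points $(r,\sigma)$,
\begin{gather}
|\partial_y\log\Psi_\Gamma|\le C_1L_\Gamma(r,y),\label{lip}\\
\big|\log\Psi_{\Gamma\cup\Gamma'}-\log\Psi_\Gamma-\log\Psi_{\Gamma'}\big|\le C_2\sum_{r'>r}\langle L_\Gamma(r'),L_{\Gamma'}(r')\rangle,\label{fact}\\
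\sum_{Y:(r,y)\to(j,x)}J(Y)\Psi_{Y^\circ}\,e^{I(Y)}\le2C_0\,G_{j-r}(x-y).\label{khas}
\end{gather}
Moreover, $|\omega(Y)-1|\le e^{I(Y)}-1$.
\end{lemma}

\begin{proof}
Put $C_1=2C_0\max\|w'/w\|_\infty$, the maximum being over the list, and $C_2=(C_1+2)^2$.

We prove \eqref{khas} by Khas'minskii's argument \cite{Kh}. Write $e^{I(Y)}$ as the product of the factors $1+(e^{v_i(Y_i)}-1)$, expand, and use $e^{v_i}-1\le Cv_i$. Apply the Markov property and \eqref{apriori} between the selected times. The term with $k$ selected times is at most $C_0C^k$ times the chain $GvGv\cdots vG$, summed over the intermediate space-time points. By \eqref{3P} and \eqref{pair},
\[
\sum_{r<i<j}\sum_zG_{i-r}(z-y)\,v_i(z)\,G_{j-i}(x-z)\le C\e\,G_{j-r}(x-y).
\]
So this term is at most $C_0(C\e)^kG_{j-r}(x-y)$, and \eqref{khas} follows for $R$ large.

We prove \eqref{lip} and \eqref{fact} by downward induction on $r$. Both are trivial for $r=T$. Assume them at time $r+1$. The function $\Psi_{\Gamma\cup\Gamma'}(r,\sigma)$ is the product of the factors at time $r+1$, which depend only on $\sigma$, and of the integral of $\Psi_{\Gamma\cup\Gamma'}(r+1,\cdot)$ against a product measure. Factorize the integrand by the induction hypothesis, and then the integral by \eqref{cov}. Finally remove the defects of $\Gamma'$ from the integral of $\Psi_\Gamma(r+1,\cdot)$, and conversely. By \eqref{lip} at time $r+1$, the last two operations change the logarithm by at most $(C_1^2+4C_1)\langle L_\Gamma(r+1),L_{\Gamma'}(r+1)\rangle$. This proves \eqref{fact} at time $r$.

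Taking $\Gamma'=Y^\circ$, we get $|\log\omega(Y)|\le I(Y)$ when $Y^\circ$ avoids the defects of $\Gamma$. Otherwise $\omega(Y)=0$ and $I(Y)\ge1$. In both cases $|\omega(Y)-1|\le e^{I(Y)}-1$. Inserting this and \eqref{khas} in \eqref{der} proves \eqref{lip} at time $r$.
\end{proof}

The next lemma shows that an observable is insensitive to marks which are distant in time. Let $\Gamma_{\le t}$ denote the set of marks of $\Gamma$ up to time $t$.

\begin{lemma}\label{lem:mix}
Let $\psi=\psi(h_t(z))$, with $\psi$ a fixed smooth function.

{\rm(i)} If $\Gamma$ and $\Gamma'$ coincide after time $j$, then $|\bE_{\Gamma'}\psi-\bE_\Gamma\psi|\le\theta(\max\{1,t-j\})$.

{\rm(ii)} If $t'\ge t$, then $|\bE_\Gamma\psi-\bE_{\Gamma_{\le t'}}\psi|\le\theta(1+t'-t)$.
\end{lemma}

\begin{proof}
For $r<t$, let $F_r(\sigma)$ be the value of $\bE_\Gamma\psi$ for the starting point $(r,\sigma)$. Set
\[
\gamma(r)=\sup_{\Gamma'}\sum_yL_{\Gamma'}(r,y)\,\sup_\sigma|\partial_yF_r(\sigma)| ,
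\]
where $\Gamma'$ ranges over the systems with a fixed, sufficiently large bound on the number of marks per time.

Under $\bE_\Gamma$ the process is Markov. Its transition from time $i-1$ to time $i$ is a product measure tilted by $\Psi_\Gamma(i,\cdot)$, and it maps $F_i$ to $F_{i-1}$. If $\Gamma'$ coincides with $\Gamma$ after time $j$, the two transitions agree for $i>j$. For any $i$, each of them gives $F_i$ a mean within $C\gamma(i)$ of its mean for the transition without marks. To see this, remove the tilt using \eqref{lip} and \eqref{cov}, applied to $e^{\eta F_i}$ with $\eta\to0$, and then remove the defects. Telescoping, we obtain for any starting point $(r,\sigma)$
\begin{equation}\label{tele}
|\bE_{\Gamma'}\psi-\bE_\Gamma\psi|\le C\sum_{r<i\le\min\{j,t-1\}}\gamma(i).
\end{equation}

Insert \eqref{B}, \eqref{tele} and \eqref{khas} in \eqref{der2}. This gives
\[
|\partial_yF_r|\le CG_{t-r}(z-y)+C\sum_{(j,x,w)\in\Gamma:\,j>r}G_{j-r}(x-y)\sum_{r<i\le\min\{j,t-1\}}\gamma(i).
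\]
Pair this with $L_{\Gamma'}(r)$, use \eqref{pair}, and sum over $j\ge i$. For one fixed function $\theta$ we find
\[
\gamma(r)\le\theta(t-r)+\sum_{r<i<t}\theta(i-r)\,\gamma(i).
\]
Since $\sum_{0<i<u}\theta(i)\theta(u-i)\le2\theta(u/2)\sum_i\theta(i)\le C\e\,\theta(u)$, induction gives $\gamma(r)\le2\theta(t-r)$. Now (i) follows from \eqref{tele}.

For (ii) we may assume that $\psi$ is positive. Then $\bE_\Gamma\psi=\Psi_{\Gamma\cup\psi}/\Psi_\Gamma$, where $\psi$ is regarded as a mark which is not a defect. Add the marks after time $t'$ one by one, in chronological order. Adding $(j,x,w)$ multiplies the numerator and the denominator by expectations of $w(h_j(x))$ for two systems which differ only at time $t$. By (i), their ratio is $1+O(\theta(j-t))$. Summing over $j>t'$ proves (ii).
\end{proof}

For the chain without marks, the Efron--Stein inequality at each step gives $\Var h_t(z)\le C\sum_{u\le t}\|G_u\|_2^2\le C\e$. Together with Lemma \ref{lem:mix}(i), applied with $\Gamma'$ empty, this shows that
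\begin{equation}\label{zero}
\bE_\Gamma[\psi(h_t(z))]=\psi(\bar h_t(z))+O(\e).
\end{equation}

For odd $\psi$ we need the error in \eqref{zero} to be proportional to the bias. Let $a$ and $\bar m_j$ be as in Theorem \ref{thm:w}(e). All marks below lie in the time range allowed there. We use only that $|\bar h_j|\le\bar m_j$ for initial conditions in $[-a,a]^\Lambda$, and that $\bar m_i\le(1+|i-j|)^{1/2}\bar m_j$.

Given $p_0\in[-a,a]^\Lambda$, let $p_\lambda=(1-\lambda)p_0+\lambda a\one$. Define a positive measure on pairs $(\lambda,Y)$, where $Y$ is a path from time $0$ to $(j,x)$, by
\[
\mathfrak p_{j,x}={\rm d}\lambda\;\dot p_\lambda(Y_0)\,J(Y)\,\Psi_{Y^\circ}(p_\lambda),\qquad 0\le\lambda\le1 .
\]
Its $\lambda$-marginal is ${\rm d}\bar h_j(x;p_\lambda)$, so its total mass is at most $2\bar m_j$.

Expand $e^{I}$ according to the first selected time, and use the Markov property, \eqref{khas} and \eqref{pair}. This gives
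\[
\mathfrak p_{j,x}[e^I]\le2\bar m_j+C\sum_{i<j}\bar m_i\,\theta(j-i)\le C\bar m_j .
\]
Splitting the path at time $i<j$ in the same way, we then obtain
\begin{equation}\label{spine}
\mathfrak p_{j,x}\big[e^{I}v_i(Y_i)\big]\le\bar m_i\,\theta(j-i),\qquad
\mathfrak p_{j,x}\big[\,|\omega-1|\,\big]\le\mathfrak p_{j,x}[Ie^I]\le C\e\,\bar m_j .
\end{equation}

\begin{lemma}\label{lem:odd}
Suppose that the functions $w$ in $\Gamma$ are even and that $\psi$ is odd. For every initial condition $p\in[-a,a]^\Lambda$ at time $0$,
\[
\bE_\Gamma[\psi(h_t(z))]=\psi(\bar h_t(z;p))+O(\e\,\bar m_t).
\]
\end{lemma}

\begin{proof}
The difference $\bE_\Gamma\psi-\psi(\bar h_t(z))$ vanishes at $p=0$, by symmetry. Both $0$ and $p$ are joined to $a\one$ by a segment as above. It therefore suffices to show that the difference changes by $O(\e\bar m_t)$ along such a segment. By \eqref{der2}, this change equals
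\[
\mathfrak p_{t,z}\Big[\omega\,\bE_{\Gamma\cup Y^\circ}[\psi']-\psi'(\bar h_t(z))\Big]+\sum_{(j,x,w)\in\Gamma}\mathfrak p_{j,x}[\omega B].
\]
The first term is $O(\e\bar m_t)$, by \eqref{zero} and \eqref{spine}.

For $j\le t$, \eqref{B} and Lemma \ref{lem:mix}(i) give $|B|\le\theta(1+t-j)$. These marks contribute at most $\sum_{j\le t}\bar m_j\,\theta(1+t-j)\le C\e\bar m_t$.

Let $j>t$ and $t'=\lfloor(t+j)/2\rfloor$. By Lemma \ref{lem:mix}(ii), we may delete all marks after time $t'$ from the three systems in \eqref{B}, at a cost $\theta(j-t)$. It remains to compare $\Gamma_{\le t'}\cup Y^\circ_{\le t'}$ with $\Gamma_{\le t'}$. Regard $C+\psi$ as a mark, and include it in the definition of $v_i$. Applying \eqref{fact} with and without this mark, and recalling that $B$ is bounded, we get
\[
|B|\le\theta(j-t)+C\sum_{i\le t'}v_i(Y_i).
\]
By \eqref{spine}, the marks with $j>t$ contribute at most
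\[
\sum_{j>t}\Big\{\bar m_j\,\theta(j-t)+\sum_{i\le(t+j)/2}\bar m_i\,\theta(j-i)\Big\}.
\]
In the double sum $|i-t|\le j-i$, and each value $u$ of $j-i$ occurs at most $2u$ times. The whole expression is thus at most $\bar m_t\sum_uu^2\theta(u)\le C\e\bar m_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:w}]
The first bound in (a) is \eqref{lip}. For the second, differentiate $m_t(a)$ repeatedly, using \eqref{chain}. Each derivative adds one path, which ends at one of $O(t)$ existing marks, and differentiates the function $w$ at that mark. The derivatives of $\phi$ are bounded by a multiple of $\phi'$. We may therefore sum over the paths in reverse order, and by Lemma \ref{lem:lip} each sum costs a factor at most $Ct\cdot t^6$.

For (b), apply \eqref{cov} and \eqref{lip} successively at times $r,r-1,\dots,1$. The marks of $X$ and $X'$ come after time $r$. By \eqref{pair}, the logarithm of the total cost is at most $\sum_{i\le r}\sum_{u>r-i}\theta(u)\le C\e$.

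Since $\rho_j(X;p)=\bE_{X_{\le j-1}}[\phi'(h_j(X_j))]$, part (c) follows from Lemma \ref{lem:mix}(i).

We turn to (d). For $D<4$ it follows from \eqref{zero}, which gives $\rho=\beta+O(\e)$. For $D\ge4$, use (c) to keep only the last $\lfloor D/2\rfloor$ marks of each path. What remains is the same path, up to a translation in space and time. So it suffices to prove the following claim: if the marks of $X$ lie at times at least $t_0+D'$, with $t_0,D'\ge1$, then shifting $X$ backward by $t_0-1$ changes $\log\Psi_X(0)$ by at most $\theta(D')$.

Give the spins at time $t_0$ the means $\lambda\phi(h_{t_0})$. For $\lambda=1$ this is the original chain. For $\lambda=0$ these spins are independent and fair, as is $\sigma_1$ when $p=0$, so we obtain the weight of the shifted path. Let $\psi=f''/f'$, which is odd. By \eqref{chain} and \eqref{der},
\[
\partial_\lambda\Psi_X=\sum_j\sum_y\sum_{Y:(t_0,y)\to(j,X_j)}J(Y)\,\Psi_{\Gamma'}\;\bE_{\Gamma'}\big[\phi(h_{t_0}(y))\,\psi(h_j(X_j))\big].
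\]
Here $Y^\circ$ avoids the marks of $X$, and $\Gamma'$ consists of $X$, of $Y^\circ$, and of a defect at $(t_0,y)$ with $w=1$.

By symmetry $\bE_{\Gamma'}[\psi(h_j(X_j))]=0$. Write $\phi=(2+\phi)-2$ and regard $2+\phi$ as a mark at time $t_0$. Lemma \ref{lem:mix}(i) then bounds the last expectation in the display by $\theta(j-t_0)$. Conditioning on $\sigma_{t_0}$ and using Lemma \ref{lem:lip}, we see that the sum of $J(Y)\Psi_{\Gamma'}$ over $y$ and $Y$ is at most $C(j-t_0)^6\Psi_X$. Hence $|\partial_\lambda\log\Psi_X|\le\sum_{u\ge D'}u^6\theta(u)$, which proves the claim and (d).

It remains to prove (e). Keep $\psi=f''/f'=(\log f')'$. By \eqref{der}, the change of $\log\Psi_X-\sum_j\log f'(\bar h_j(X_j))$ along a segment $p_\lambda$ is
\[
\sum_j\mathfrak p_{j,X_j}\Big[\omega\,\bE_{X\cup Y^\circ}[\psi(h_j(X_j))]-\psi(\bar h_j(X_j))\Big].
\]
All functions $w$ in $X\cup Y^\circ$ are even. By Lemma \ref{lem:odd}, the expectation equals $\psi(\bar h_j(X_j))+O(\e\bar m_j)$. Moreover $|\psi(\bar h_j(X_j))|\le C\bar m_j$. By \eqref{spine}, the $j$-th term is therefore $O(\e\bar m_j^2)$. Applying this to the segments from $0$ and from $p$ to $a\one$ proves (e).
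\end{proof}

\end{document}
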